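\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Azimuthal vorticity and blow-up]{The maximum of the azimuthal vorticity does not control blow-up for axisymmetric 3D Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mul}[1]{[\![#1]\!]}

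\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\begin{document}

\begin{abstract}
A Besov norm of the azimuthal vorticity $\omega^\theta$ is known to control the regularity of axisymmetric solutions to the 3D Euler equation. We show that the maximum norm does not. For every $\gamma>0$ there is a smooth, unforced, finite energy solution on $\R^3$ which blows up at time $1$, although $\|\omega^\theta(t)\|_{L^\infty}\leq(1-t)^{-\gamma}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $u$ solve the incompressible Euler equation
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla P=0,\qquad \Div u=0,\qquad x\in\R^3,\ \ t\in[0,T^*),
\end{equation}
where $u(0)=u^0\in H^\infty(\R^3)=\bigcap_mH^m(\R^3)$ and $T^*$ is the maximal time of existence. We take $u$ axisymmetric, so that its cylindrical components $u^r,u^\theta,u^z$ depend only on $(t,r,z)$. The circulation $ru^\theta$ is then transported by the meridional velocity $u^re_r+u^ze_z$. This velocity is determined by a single component of the vorticity $\omega=\curl u$, namely
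$$
\omega^\theta=\partial_zu^r-\partial_ru^z.
$$

By the theorem of Beale, Kato and Majda \cite{BKM}, $T^*<\infty$ forces $\int_0^{T^*}\|\omega\|_{L^\infty}dt=\infty$. It is natural to ask whether $\omega$ can be replaced by $\omega^\theta$ in this statement. Chae and Kim \cite{ChaeKim} obtained a criterion on $\omega^\theta$ alone, at the price of a logarithmic factor containing a H\"older norm. Chae \cite{Chae} then proved that $T^*<\infty$ forces
\begin{equation}\label{chae}
\int_0^{T^*}\|\omega^\theta(t)\|_{\dot B^0_{\infty,1}}\,dt=\infty.
\end{equation}
For the planar model of the problem, the inviscid Boussinesq system, the criterion with the maximum norm was stated by E and Shu \cite{EShu}. Danchin \cite{Danchin} pointed out a gap in the proof, and the question is raised again in \cite{CKY,EJ,ChaeWolf}. We prove that for the Euler equation the answer is negative.

\begin{theo}\label{main}
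Let $\gamma>0$ and $\eps>0$. There is a divergence free axisymmetric $u^0\in H^\infty(\R^3)$ whose solution to (\ref{euler}) has $T^*=1$ and $\limsup_{t\to1}\|\omega^z(t)\|_{L^\infty}=\infty$, while for all $0\leq t<1$
$$
\|\partial_zu^r(t)\|_{L^\infty}\leq\frac{\eps}{(1-t)^\gamma},\qquad \|\partial_ru^z(t)\|_{L^\infty}\leq\frac{\eps}{(1-t)^\gamma}.
$$
\end{theo}

Choosing $\gamma<1/q$ gives the following consequence.

\begin{cor}
Let $1\leq q<\infty$. Smooth axisymmetric solutions to (\ref{euler}) can blow up at time $1$ with an arbitrarily small norm $\|\omega^\theta\|_{L^q(0,1;L^\infty)}$. In particular, (\ref{chae}) is false if $\dot B^0_{\infty,1}$ is replaced by $L^\infty$, $BMO$ or $\dot B^0_{\infty,\infty}$.
\end{cor}

Our method does not decide the case $q=\infty$.

\vskip0.3cm
The existence of singularities is by now known. Elgindi \cite{Elgindi} obtained them from $C^{1,\alpha}$ data, and Chen and Hou \cite{ChenHou} from smooth data in the presence of a boundary. Blow-up from smooth data, without force or boundary, was obtained by OpenAI \cite{OpenAI} (see \cite{Zheng}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. Smooth axisymmetric examples are constructed in \cite{Axi1,Axi2}. To our knowledge, none of these works gives a singularity with $\omega^\theta\in L^1(0,T^*;L^\infty)$.

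We do not use these theorems, but we borrow several ideas. The cascade in which each scale amplifies the next is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, and cellular layers with diagonal deformation appear in their work with La\'in-Sanclemente \cite{CLM}. Removing errors through a coercive boundary value problem for the displacement comes from \cite{OpenAI,ABC}, and is related to the minimality criterion of Brenier \cite{Brenier}. Elgindi and Pasqualotto \cite{EP} used the centrifugal instability to produce $C^{1,\alpha}$ singularities. That weak vorticity on many scales can induce a strong strain is the mechanism of \cite{BC,BL,Elgindi}.

\vskip0.3cm
Here is the idea of the construction. Near a circle where $(ru^\theta)^2$ decreases outward, short waves grow at some large rate $\sigma$. A cellular wave whose displacement gradient is $\alpha\ll1$ carries an azimuthal vorticity of size $\alpha\sigma$. At a corner of the cells this vorticity vanishes and the wave is a pure strain. We nest about $\alpha^{-1}\log\sigma$ waves, each at a corner of the previous one. Their strains add up, and their vorticities do not. The fluid is squeezed in the radial direction, and $\sigma$ is replaced by a large power of $\sigma$. The instability amplifies by a factor $\exp(\sigma^{\beta_0})$ with $\beta_0$ close to $1$, so smooth data can pay for almost $\sigma$ nested scales. We can therefore take $\alpha\sigma$ to be a small power of $\sigma$.

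The difficulty is that consecutive scales are separated only by a power of $\sigma$. The error made by one wave is far too large to be moved into smooth initial data. It has to be corrected by a displacement which itself decays exponentially backward in time.

\vskip0.3cm
We work in Lagrangian variables, on the time interval $[-1,0]$. A map from $\R^3$ to $\R^3$ is called \emph{symmetric} if it commutes with all the orthogonal transformations which preserve the $z$ axis. It has the form $X=X_1e_z+X_2e_r$; the indices $1,2$ always refer to $e_z,e_r$. Its gradient is block diagonal, with $\theta\theta$ entry $X_2/r$, and is diagonal on the circle $\cC=\{r=1,\ z=0\}$.

Fix an even function $\psi\in C_c^\infty(-1/2,1/2)$, with $0\leq\psi\leq1$ and $\psi=1$ near $0$. For large $\lambda$ and $K$, the circulation of the particle with label $y$ is
$$
\Gamma(y)=\lambda^{-1}\psi(z/\lambda^K)\,\psi(r-1)\sqrt{2-\tanh(\lambda^4(r-1))},\qquad \Theta=\Gamma^2.
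$$
Let $\Phi(r)$ be smooth, constant near $0$, and equal to $-1/(2r^2)$ for $r\geq1/4$. With $F=\nabla X$, the meridional flow $X(t,y)$ has to solve
\begin{equation}\label{lag}
\cR_1(X):=\det F-1=0,\qquad \cR_2(X):=\curl\big(F^T\ddot X-\Theta\nabla(\Phi\circ X)\big)=0.
\end{equation}
To any symmetric $X$ with $F$ invertible we attach
$$
U=\dot FF^{-1},\qquad b=\Phi'(X_2)F^{-T}\nabla\Theta,\qquad G=-b_2.
$$
So $U$ is the gradient of the meridional velocity and $-G$ is Rayleigh's discriminant. The \emph{defect}
$$
\dd=|U_{12}|+|U_{21}|+(U_{11})_-+\big(|U_{22}|-C_0\sqrt{G_+}\big)_++|t|\,(|b_1|+G_-)
$$
measures the distance to a pure radial squeezing of an unstable profile. The absolute constant $C_0$ is defined in Lemma \ref{wave}.

We may assume that $\gamma=11\delta$ with $0<\delta\leq1/100$, and that $\eps\leq\min(\eps_0/2,1/10)$, where $\eps_0$ is the constant of Lemma \ref{coer}. A symmetric solution $X$ to (\ref{lag}) on $[-1,0]$ is \emph{admissible of order $m$ and level $\sigma$} if $G(0,\cdot)=\sigma^2$ on $\cC$ and if, at all points,
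\begin{align}
&\max\big(|t|^\gamma\dd,\ |X-y|,\ |\dot X|\big)\leq(1-1/\sigma)\eps,\label{A1}\\
&|U|+|b_1|+G_-\leq\sigma^{3\delta},\qquad G\leq2\sigma^2,\label{A2}\\
&|F|+|\dot F|+|\ddot F|\leq\sigma^{10},\qquad \|X-y\|_{C^2([-1,0];H^m)}\leq\exp(\sigma^\delta).\label{A3}
\end{align}

Section \ref{linear} deals with the linearized equation. In Section \ref{exact} we use it to correct approximate solutions, and we obtain a starting point.

\begin{prop}\label{prop1}
There is $K$ such that, for every large $\lambda$, there exists an admissible flow of order $10$ and level $\sigma\in[\lambda/2,2\lambda]$.
\end{prop}

The waves are built in Section \ref{cells}. They are nested in Section \ref{nest}, with the following outcome.

\begin{prop}\label{prop2}
For every even $m\geq10$ there is $\sigma_*(m)$, independent of $\lambda$, with the following property. Let $X$ be admissible of order $m$ and level $\sigma\geq\max(\sigma_*(m),\lambda/2)$. Then there is $X^+$, admissible of order $m+2$ and level $\sigma_+\in[\sigma^{1/\delta}/2,2\sigma^{1/\delta}]$, such that
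\begin{equation}\label{close}
\|X^+-X\|_{C^2([-1,-\sigma^{-7\delta}];H^{m/2-1})}\leq e^{-\sqrt\sigma}.
\end{equation}
\end{prop}

Let us deduce Theorem \ref{main}. Start from Proposition \ref{prop1} with $\lambda$ large, and iterate Proposition \ref{prop2}. A flow of order $m+2$ is also of order $m$, so we may raise the order only once the level is large enough. This gives flows $X^n$ whose levels $\sigma_n$ and orders tend to infinity. By (\ref{close}), $X^n-y$ converges in $C^2([-1,t];H^m)$ for all $t<0$ and all $m$. The limit $X$ solves (\ref{lag}), with $|X-y|\leq\eps$ and $\dd\leq\eps|t|^{-\gamma}$. Each $X(t)$ is a proper local diffeomorphism of $\R^3$, hence a diffeomorphism. Set
$$
u=\dot X\circ X^{-1}+r^{-1}(\Gamma\circ X^{-1})e_\theta\in C^1([-1,0);H^\infty).
$$
The circulation $ru^\theta$ is transported and supported in $r>1/4$. The equation $\cR_2=0$ says that the meridional acceleration equals $(u^\theta)^2e_r/r$ up to a gradient. So $u$ solves the Euler equation. The bounds of the theorem follow from $U_{12}=\partial_ru^z\circ X$ and $U_{21}=\partial_zu^r\circ X$.

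On $\cC$, the flow $X^n$ satisfies $|\partial_t\log G|\leq C\sigma_n^{3\delta}$, hence $G=(1+o(1))\sigma_n^2$ at the time $-\sigma_n^{-7\delta}$. By (\ref{close}) and (\ref{A3}) the same is true for $X$. Since $G=-2\Gamma\,(r^{-2}\omega^z)\circ X$, the component $\omega^z$ is unbounded as $t\to0$. A shift of time ends the proof.

\vskip0.3cm
From now on $\sigma\geq\lambda/2$, so that $|\nabla^i\Theta|\leq C_i\sigma^{4i}$. We set
$$
J=(\log\sigma)^3,\quad \kappa=\sigma^{-\delta},\quad \beta=\sigma^{4\delta-1},\quad \tau=\sigma^{1-7\delta},\quad \alpha=\sigma^{9\delta-1}.
$$
In an expression $\sigma^C$, the exponent depends only on $\delta$ and $m$. The integer $M=M(\delta,m)$ is much larger than all these exponents, and $\sigma$ is large in terms of $\delta,m,M,\eps$. We write $f\lessapprox g$ if $|f|\leq(\log\sigma)^{C'}g$, where $C'$ may also depend on $M$. A prime on a function of time is a derivative in $s=\sigma t$.

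\section{Centrifugal instability and the linearized equation}\label{linear}

Let $\PP$ be the Leray projection and $\QQ=1-\PP$. For a map $Y=y+\zeta$ with $F=\nabla Y$, define
$$
\cN(Y)=\Big(\QQ\int_0^1\adj(I+\vartheta\nabla\zeta)\zeta\,d\vartheta,\ \ \PP\big(F^T\ddot Y-\Theta\nabla(\Phi\circ Y)\big)\Big).
$$
By Piola's identity $\Div(\adj F\,w)=\operatorname{tr}(\adj F\,\nabla w)$, we have $\Div\cN_1=\cR_1$. Also $\curl\cN_2=\cR_2$, so (\ref{lag}) is equivalent to $\cN=0$. Since $\PP$ annihilates gradients, the derivative of $\cN$ is
$$
L_Yw=\Big(\QQ(\adj F\,w),\ \ \PP\big(F^T\ddot w-\ddot F^Tw+(w\cdot\nabla\Phi(Y))\nabla\Theta\big)\Big).
$$

We need two settings, each made of a time interval and a weight $W\leq1$:
\begin{itemize}
\item[(I)] the interval $[-1,0]$, with $W=1$;
\item[(II)] the interval $[-\tau/\sigma,0]$, with $W=e^{\phi}$ and $\phi=\kappa s/2+\kappa s^2/(8\tau)$.
\end{itemize}
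In (II), note that $\kappa/4\leq\phi'\leq\kappa/2$ and $\phi''=\kappa/(4\tau)$. A symmetric map $Y$ on the interval is called \emph{good} if
\begin{gather*}
|Y-y|,\ |\dot Y|\leq1/5,\qquad |F|+|\dot F|+|\ddot F|\leq\sigma^{3/\delta},\qquad |t|\,\dd\leq\eps_0,\\
|\cR_1|+|\partial_t\cR_1|+|\partial_t^2\cR_1|+|\cR_2|\leq\sigma^{-M},
\end{gather*}
and if moreover, in setting (II),
\begin{equation}\label{slow}
|U|+|b_1|+G_-\leq2\sigma^{3\delta},\qquad G\leq3\sigma^2\qquad\text{for } s\leq-J.
\end{equation}

The substitution $w=FZ$ gives $L_Yw=(\QQ(\det F\,Z),\PP\cK Z)$, where
$$
\cK Z=\partial_t(F^TF\dot Z+\Omega Z)+\big(Z\cdot\nabla(\Phi\circ Y)\big)\nabla\Theta,\qquad \Omega=F^T(U-U^T)F.
$$
With $\tilde w=F\tilde Z$, the bilinear form of $-\cK$ and the associated energy are
\begin{align*}
\cB(Z,\tilde Z)&=\iint F\dot Z\cdot F\dot{\tilde Z}+(U-U^T)w\cdot F\dot{\tilde Z}-w_2\,b\cdot\tilde w,\\
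\cE(Z)&=\iint|F\dot Z|^2+G_+w_2^2.
\end{align*}
The instability enters $\cB$ with the favorable sign, and this gives coercivity.

\begin{lemm}\label{coer}
There is $\eps_0>0$, depending only on $C_0$, with the following property. Let the integrals be taken over $[t_0,0]\times\R^3$, where $|t|\dd\leq\eps_0$. If $Z\in H^1(t_0,0;L^2)$ is symmetric and $Z(0)=0$, then
$$
\cB(Z,Z)\geq\cE(Z)/2,\qquad \|w(t)\|_{L^2}^2\leq C|t|\,\cE(Z).
$$
\end{lemm}

\begin{proof}
We have $\dot w=Uw+F\dot Z$. Integrate this backward from $w(0)=0$. In the first component, the term $(U_{11})_+w_1$ produces an integrating factor which is at most $1$. Therefore
$$
|w(t)|\leq C\int_t^0\Big(|F\dot Z|+\sqrt{G_+}\,|w_2|+\eps_0\frac{|w|}{|\tilde t|}\Big)d\tilde t.
$$
For $\eps_0$ small, Hardy's inequality yields $\iint|w|^2/t^2\leq C\cE$. The second claim follows by Cauchy--Schwarz. The first one follows from $|\cB(Z,Z)-\cE|\leq C\eps_0\cE$.
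\end{proof}

For a field $w$ and a pair $f=(f_1,f_2)$, always with $f_1=\QQ f_1$ and $f_2=\PP f_2$, let
$$
\|w\|_0=\sup_tW^{-1}\sum_{j\leq2}\|\partial_t^jw\|_{L^2},\qquad \|f\|_0=\|f_1\|_0+\sup_tW^{-1}\|f_2\|_{L^2}.
$$
All the time derivatives which appear in such norms are required to be continuous.

\begin{lemm}\label{solve}
If $Y$ is good, then $L_Y$ has, on symmetric fields, a linear right inverse of norm at most $\sigma^C$ for $\|\cdot\|_0$.
\end{lemm}

\begin{proof}
By a Neumann series we may replace $\det F$ by $1$. After subtracting $f_1$ from $Z$, it remains to solve $\PP\cK Z=f$ with $Z(t)$ in the space $\mathcal V$ of symmetric divergence free $L^2$ fields. It is enough to find a weak solution with $W^{-1}Z$ and $W^{-1}\dot Z$ bounded in $L^2_{t,y}$ by $\sigma^C\sup_t W^{-1}\|f\|_{L^2}$. Indeed $\PP F^TF$ is invertible on $\mathcal V$, with inverse bounded by $\sigma^C$. So the equation gives $Z\in C^2_t$, with the required bound on each time interval of length $1/\sigma$. In setting (I), Lemma \ref{coer} and the Lax--Milgram theorem provide the weak solution.

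In setting (II) we use $s$ as the time variable. This divides $U$ by $\sigma$, and $\Theta$ and $b$ by $\sigma^2$. It does not change $|t|\dd$. Let $s_0=-J-1$. We denote by $\cB_0$ the part of $\cB$ coming from $[s_0,0]$, and $\cE$ refers to this interval. Equip $\mathcal V$ with the norm $|Z|=\|F(s_0)Z\|_{L^2}$. By (\ref{slow}) and $\beta\tau\ll1$, on $[-\tau,-J]$ the integrand of $\cB$ reads
$$
\langle\mathsf gZ',\tilde Z'\rangle+\langle\mathsf oZ,\tilde Z'\rangle+\langle\mathsf aZ,\tilde Z\rangle,
$$
with bounded operators such that $\mathsf g=\mathsf g^*$, $\mathsf g(s_0)=1$, and
\begin{equation}\label{frozen}
\|\mathsf g'\|+\|\mathsf o\|+\|\mathsf a'\|+\|\mathsf a-\mathsf a^*\|+\|\mathsf a(s_0)-\cA\|\leq C\beta.
\end{equation}
Here $\cA$ is the self-adjoint operator given by $\langle\cA Z,\tilde Z\rangle=\int G_+w_2\tilde w_2$ at time $s_0$. It satisfies $0\leq\cA\leq3$. On test functions $\tilde Z\in H^1_0(-\tau,0;\mathcal V)$ we use the norm
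$$
\|\tilde Z\|_*^2=\int_{-\tau}^{s_0}W^2(|\tilde Z|^2+|\tilde Z'|^2)\,ds+\cE(\tilde Z).
$$
Let $\cF$ be a linear functional of norm $1$. We construct, linearly in $\cF$, a field $Z$ with weighted $H^1$ norm at most $\sigma^C$, such that $\cF-\cB(Z,\cdot)$ has norm at most $1/2$. The lemma then follows by iteration.

\vskip0.2cm
\emph{Early times.} We use a Carleman estimate with convex weight, in the spirit of \cite{AN}. For $\tilde Z\in C^2_c(-\tau,-J;\mathcal V)$, put $x=W\tilde Z$ and $g=W[(\mathsf g\tilde Z')'-\mathsf o^*\tilde Z'-\mathsf a^*\tilde Z]$. Then
$$
g=\mathsf g\big(x''-2\phi'x'+(\phi'^2-\phi'')x\big)-\tfrac12(\mathsf a+\mathsf a^*)x+O(\beta)(|x|+|x'|).
$$
Pair with $-x'$ and integrate by parts, using (\ref{frozen}):
$$
\int2\phi'\langle\mathsf gx',x'\rangle+\phi'\phi''\langle\mathsf gx,x\rangle\leq\int|g||x'|+C\beta\int\big(|x|^2+|x'|^2\big).
$$
The last term is absorbed, since $\beta\ll\kappa^2/\tau$. Hence
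$$
\|\tilde Z\|_*\leq C\tau^{1/2}\kappa^{-3/2}\|g\|_{L^2}\leq\sigma^{1/2}\|g\|_{L^2}.
$$
By duality there is $Z^1$, with $\|W^{-1}Z^1\|_{L^2}\leq\sigma^{1/2}$, solving on $(-\tau,-J)$
$$
(\mathsf gZ^1)''=((\mathsf g'-\mathsf o)Z^1)'+\mathsf aZ^1-\cF
$$
in the sense of distributions. Read on unit intervals, this equation also gives $\|W^{-1}(Z^1)'\|_{L^2}\leq C\sigma^{1/2}$. Multiply $Z^1$ by a cutoff equal to $1$ for $s\leq s_0+1/2$ and to $0$ for $s\geq-J$. The functional $\cF_1=\cF-\cB(Z^1,\cdot)$ now vanishes on test functions supported in $s\leq s_0+1/2$. It depends only on the restriction of $\tilde Z$ to $[s_0,0]$, and by Lemma \ref{coer}
$$
\cF_1(\tilde Z)\lessapprox\sigma^{1/2}\cE(\tilde Z)^{1/2}.
$$

\vskip0.2cm
\emph{Late times.} Let $\Pi$ be the spectral projection of $\cA$ on $[0,\kappa^2]$. Its range consists of the modes which cannot be made to decay backward in time. We remove them by a relabeling of the particles. To $\hat Z\in H^1(s_0,0;\mathcal V)$ with $\hat Z(0)=0$ we associate the time independent field $Z^0=\Pi\hat Z(s_0)$, and
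$$
Z^2=\hat Z-Z^0\ \text{ for } s\geq s_0,\qquad Z^2=e^{(s-s_0)\sqrt\cA}(1-\Pi)\hat Z(s_0)\ \text{ for } s\leq s_0.
$$
We choose $\hat Z$ so that, for all $\tilde Z$ in the same space,
\begin{equation}\label{robin}
\cB_0(\hat Z,\tilde Z)+\big\langle\sqrt\cA(1-\Pi)\hat Z(s_0),\tilde Z(s_0)\big\rangle-\cB_0(Z^0,\tilde Z)=\cF_1(\tilde Z).
\end{equation}
The first form is coercive and the second one is nonnegative. Let us check that the third one is small. Since $Z^0$ does not depend on time, the definition of $\cR_2$ gives
$$
\cK Z^0=(Z^0\cdot\nabla\Theta)\nabla(\Phi\circ Y)+\cR_2\times Z^0.
$$
The function $Z^0\cdot\nabla\Theta$ can be evaluated at time $s_0$. As $\Phi'(Y_2)$ is bounded above and below on the support of $\Theta$,
$$
\|Z^0\cdot\nabla\Theta\|_{L^2}\leq C\langle\cA Z^0,Z^0\rangle^{1/2}+C\beta|Z^0|\leq C\kappa|Z^0|.
$$
Integrate by parts in time in $\cB_0(Z^0,\tilde Z)$. The boundary term at $s_0$ is bounded by $C\beta|Z^0||\tilde Z(s_0)|$, and $|\tilde Z\cdot\nabla(\Phi\circ Y)|\leq C|F\tilde Z|$ pointwise. With Lemma \ref{coer} we find
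$$
\cB_0(Z^0,\tilde Z)\lessapprox\kappa\,\cE(\hat Z)^{1/2}\cE(\tilde Z)^{1/2}.
$$
So Lax--Milgram solves (\ref{robin}), with $\cE(\hat Z)^{1/2}+|\hat Z(s_0)|\lessapprox\sigma^{1/2}$.

The left hand side of (\ref{robin}) is what $\cB(Z^2,\tilde Z)$ becomes when $(\mathsf g,\mathsf o,\mathsf a)$ is replaced by $(1,0,\cA)$ on $[-\tau,s_0]$. By (\ref{frozen}) and $W\geq e^{\kappa s/2}$,
\begin{align*}
\cB(Z^2,\tilde Z)-\cF_1(\tilde Z)&\lessapprox\beta\sigma^{1/2}\int_{-\tau}^{s_0}(1+s_0-s)e^{\kappa(s-s_0)}(|\tilde Z|+|\tilde Z'|)\,ds\\
&\lessapprox\beta\sigma^{1/2}\kappa^{-3/2}\|\tilde Z\|_*.
\end{align*}
The last factor in front of $\|\tilde Z\|_*$ is a negative power of $\sigma$. Hence $Z=Z^1+Z^2$ has the required properties.
\end{proof}

\section{Approximate and exact solutions}\label{exact}

We now pass to higher norms and to the nonlinear equation, and then prove Proposition \ref{prop1}. Derivatives are measured at a scale $\rho(y)$, of one of two kinds:
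$$
\rho=\rho_0\quad\text{(uniform scale)},\qquad \rho=\rho_0+\sqrt{\rho_0}\,\psi(r)\quad\text{(graded scale)}.
$$
The graded scale is coarser near the axis, where axisymmetry does not improve the Sobolev embedding. For $m\geq10$ even, let $|g|_k=\sum_{i\leq k}\|\rho^i\nabla^ig\|_{L^2}$. The norms $\|w\|$ and $\|f\|$ are defined like $\|\cdot\|_0$, with $|\cdot|_m$ in place of the $L^2$ norm. We also set
\begin{gather*}
\langle g\rangle=\sup_y\|\nabla_xg(y+\rho(y)x)\|_{H^{m-2}(|x|<1)},\qquad [g]=\|g\|_{L^\infty}+\langle g\rangle,\\
\osc Y=\sup_t\sum_{j\leq2}\langle\partial_t^j\nabla Y\rangle,\qquad \mul w=\sup_t\Big(\|w\|_{L^\infty}+\|\dot w\|_{L^\infty}+\sum_{j\leq2}[\partial_t^j\nabla w]\Big).
\end{gather*}
The next facts are obtained by rescaling the balls $B(y,\rho(y))$ to unit size. First, $[gh]\leq C[g][h]$ and $|gh|_{m-1}\leq C[g]|h|_{m-1}$. Second, for two scales $\tilde\rho\leq\rho$,
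\begin{equation}\label{zoom}
\langle g\rangle_{\tilde\rho}\leq C\sup(\tilde\rho/\rho)\,\langle g\rangle_\rho.
\end{equation}
Third, by interior elliptic regularity,
\begin{equation}\label{divcurl}
|g|_m\leq C\big(\|g\|_{L^2}+|\rho\Div g|_{m-1}+|\rho\curl g|_{m-1}\big).
\end{equation}
The divergence of the first component of $L_Yw$ and the curl of the second contain at most one space derivative of $Y$ and of $w$. So, as in Ebin and Marsden \cite{EM}, no derivative is lost. For maps whose gradients satisfy $[\partial_t^jF]\leq\sigma^C$, $j\leq2$, we get
\begin{equation}\label{lip}
\|(L_Y-L_{\tilde Y})w\|\leq\sigma^C\mul{Y-\tilde Y}\,\|w\|,
\end{equation}
and the same bound holds for $\|\cdot\|_0$. Finally, for axisymmetric $w$,
\begin{equation}\label{sob}
\mul w\leq C\mathsf e\|w\|,\qquad \mathsf e=\rho_0^{-5/2}\ \text{(uniform scale)},\qquad \mathsf e=\rho_0^{-2}\ \text{(graded scale)}.
\end{equation}
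To see the graded case, note that the horizontal slab of thickness $2\rho(y)$ around $y$ contains about $1+r/\rho(y)$ disjoint rotated copies of $B(y,\rho(y))$. Hence the contribution of $y$ to $\mul w$ is at most the norm of $w$ in this slab, multiplied by
\begin{equation}\label{slab}
C\rho^{-2}(\rho+r)^{-1/2}\leq C\rho_0^{-2}(\rho_0/\rho)^{1/2}.
\end{equation}

\begin{lemm}\label{correct}
Let $Y$ be good, with $\osc Y+\sup\rho\leq\sigma^{-M}$. Then $L_Y$ has, on symmetric fields, a right inverse $\cS$ of norm at most $\sigma^C$ for $\|\cdot\|$. Assume moreover that $v_1$ is symmetric and
$$
\mul{v_1}+\mathsf e\|\cN(Y+v_1)\|\leq\sigma^{-M}.
$$
Then there is a symmetric $v$ with $\cN(Y+v_1+v)=0$ and $\|v\|\leq\sigma^C\|\cN(Y+v_1)\|$.
\end{lemm}

\begin{proof}
Let $\bar Y(t,y)=\int Y(t,y+\rho(y)x)\varphi(x)\,dx$, where $\varphi$ is a radial mollifier supported in the unit ball. Then $\mul{Y-\bar Y}$ and $\|\rho^i\nabla^i\partial_t^j\nabla\bar Y\|_{L^\infty}$, for $1\leq i\leq m$ and $j\leq2$, are at most $\sigma^{C-M}$. By (\ref{lip}), the conclusion of Lemma \ref{solve} holds for $L=L_{\bar Y}$, and it suffices to invert this operator.

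Let $\cM=(1-\Div\rho^2\nabla)^{m/2}$ act on Cartesian components. It is invertible, it preserves symmetry, and $\|\cM g\|_{L^2}$ is equivalent to $|g|_m$ uniformly in $\rho_0$. In the commutator $[\partial_i,\cM]$ every term carries a derivative of $\rho$, and there is no term of order zero. Thus
$$
\|[\partial_i,\cM]g\|_{L^2}\leq C\sigma^{-M}|\nabla g|_{m-1}.
$$
Applying this to scalar and vector potentials, we see that $\PP\cM\QQ$ and $\QQ\cM\PP$, hence $[\cM,\PP]$, have norm at most $C\sigma^{-M}$ from $|\cdot|_m$ to $L^2$. By Leibniz's rule, the commutators of $\cM$ with the coefficients of $L$ have norm at most $\sigma^{C-M}$.

Given $f$, solve $L\tilde w=(\QQ\cM f_1,\PP\cM f_2)$ by Lemma \ref{solve}, and let $w=\cM^{-1}\tilde w$. Then $\|w\|\leq\sigma^C\|f\|$, and the commutator bounds give $\|Lw-f\|\leq\sigma^{C-M}\|f\|$. A Neumann series yields $\cS$.

With $v=\cS f$, the nonlinear equation is the fixed point problem
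$$
f=f-\cN(Y+v_1+\cS f).
$$
The derivative of the right hand side is $(L_Y-L_{Y+v_1+\cS f})\cS$. By (\ref{lip}) and (\ref{sob}), its norm is at most $\sigma^{C-M}$ on the ball of radius $2\|\cN(Y+v_1)\|$. The contraction principle applies.
\end{proof}

The error of a localized wave is small pointwise, but it is spread over so many cells that $\mathsf e\|\cN\|$ is not small. We gain the missing factor by averaging over translations. Let $\TT$ be the translation of functions by $he_z$.

\begin{lemm}\label{average}
Let $Y$ be as in Lemma \ref{correct}, for a graded scale, and let $h\geq\rho_0$. Assume that for some $D\geq1$ and some integer $\Lambda$ with $D^2\Lambda^{-1/2}\leq\sigma^{-2M}$,
$$
\|\cN(Y)\|\leq D\rho_0^2,\qquad \|(\TT-1)\cN(Y)\|\leq\frac{D\rho_0^2}{\Lambda^2},\qquad \|\TT L_Y\TT^{-1}-L_Y\|\leq\frac D{\Lambda^2}.
$$
Then there is a symmetric $v$ with $\cN(Y+v)=0$, $\mul v\leq\sigma^{-M}$ and $\|v\|\leq\sigma^CD\rho_0^2$.
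\end{lemm}

\begin{proof}
Let $f=\cN(Y)$, and consider the symmetric field
$$
v_1=-\frac1{2\Lambda+1}\sum_{|i|\leq\Lambda}\TT^i\cS f.
$$
Since $\TT$ is an isometry, $\|v_1\|\leq\sigma^CD\rho_0^2$, and telescoping gives $\|L_Yv_1+f\|\leq\sigma^CD^2\rho_0^2/\Lambda$. The translates of a slab of thickness $2\rho(y)$ overlap at most $3\rho(y)/\rho_0$ times. By Cauchy--Schwarz, the norm of $v_1$ in such a slab is at most $C(\rho(y)/(\Lambda\rho_0))^{1/2}\|\cS f\|$. Then (\ref{slab}) gives $\mul{v_1}\leq\sigma^CD\Lambda^{-1/2}$, and (\ref{lip}) gives
$$
\|\cN(Y+v_1)\|\leq\sigma^CD^2\Lambda^{-1/2}\rho_0^2.
$$
We conclude by Lemma \ref{correct} and (\ref{sob}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Take $\sigma=\lambda$, $m=10$, $K=20M$, the uniform scale $\rho_0=\lambda^{-M}$, and $Y=y$ in setting (I). The formula for $\Gamma$ gives
$$
U=0,\qquad |b_1|+|\cR_2|\leq C\lambda^{-K},\qquad -C\lambda^{-2}\leq G\leq(1+o(1))\lambda^2,
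$$
and $G=\lambda^2$ on $\cC$. So $Y$ is good. We can write $\Theta\nabla\Phi=\psi^2(z/\lambda^K)\nabla P_0(r)$, with $P_0$ bounded and supported in $r\leq3/2$. Hence
$$
\cN(Y)=\big(0,\PP(P_0\nabla\psi^2(z/\lambda^K))\big),\qquad \|\cN(Y)\|\leq C\lambda^{-K/2}.
$$
Lemma \ref{correct} gives a solution $y+v$ with $\mul v\leq\lambda^{-M}$ and $\|v\|_{C^2H^{10}}\leq\lambda^C$. It is admissible, of level $\lambda+o(1)$.
\end{proof}

\section{Cellular waves and their vorticity}\label{cells}

In this section the background is a planar diagonal strain. Let $A,B,c$ be positive $C^1$ functions of $s\in[-\tau,0]$, and $a=\log A$. We assume that
\begin{equation}\label{hyp}
\begin{gathered}
|a|\leq10^{-2}\ \text{ on }[-\tau,-J],\qquad \int(a')_-\leq1,\qquad |a'|\leq J,\\
|g|\leq10^{-2}\ \text{ and }\ |g'|\leq1/\tau\quad\text{for } g=\log(AB)\text{ and } g=\log(Ac).
\end{gathered}
\end{equation}
Write $\{f,g\}=\partial_1f\partial_2g-\partial_2f\partial_1g$ for functions of $\xi\in\R^2$. For the map $(A(\xi_1+V^1),B(\xi_2+V^2))$, the planar version of (\ref{lag}) is
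\begin{equation}\label{planar}
\begin{gathered}
\Div V+\{V^1,V^2\}=0,\qquad Q'=c\,\partial_1V^2,\\
Q=A^2\{(V^1)',\xi_1+V^1\}+B^2\{(V^2)',\xi_2+V^2\}.
\end{gathered}
\end{equation}
The function $Q$ is the vorticity of this map multiplied by its Jacobian. We expand in powers of the amplitude, as in Grenier \cite{Grenier}. The first order is the short wave equation of \cite{FV,LH}. Set
$$
\mu=A^2+B^2,\qquad \nu=\sqrt{c/\mu},\qquad \Psi(s)=\alpha\exp\Big(-\int_s^0\nu\Big).
$$
The point of the next lemma is that no power of $A$ is lost.

\begin{lemm}\label{wave}
Let $n=1000M$. There are trigonometric polynomials $V_j(s,\xi)$, $1\leq j\leq n$, of degree at most $j$ in each variable, such that $V=\sum\chi^jV_j$ solves (\ref{planar}) up to terms of degree greater than $n$ in the parameter $\chi$. The component $V^i_j$ is odd in $\xi_i$ and even in the other variable. The coefficients of $V_j,V_j',V_j''$, and those of the term of degree $j$ in $Q$, are $\lessapprox\Psi^j$. Moreover
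$$
V_1=\eta(s)(\sin\xi_1\cos\xi_2,-\cos\xi_1\sin\xi_2),\qquad \eta>0,\quad \eta(0)=\alpha,\quad 0\leq\eta'\leq\tfrac12C_0\eta,
$$
where $C_0$ is an absolute constant.
\end{lemm}

\begin{proof}
By (\ref{hyp}), $a\geq-2$, so $c$, $\nu$ and $1/(\mu\nu)$ are bounded by absolute constants. We have $(\mu\nu)^2=Ac\,(e^a+(AB)^2e^{-3a})$, which increases with $a$ when $a\geq1$. Since the total variation of $\min(a,1)$ is bounded,
\begin{equation}\label{bv}
\int\big((\log(\mu\nu))'\big)_-\leq C.
\end{equation}
On $[-\tau,-J]$ we have $\nu\geq0.65$. Therefore $\int_{-\tau}^s\Psi^j\leq(J+2)\Psi^j(s)$.

\vskip0.2cm
For $j=1$ the equations are $\eta'=q/\mu$ and $q'=c\eta$. Start from $\eta=q=\Psi$ at $s=-\tau$. Both functions are positive and increasing. The function $e=\eta+q/(\mu\nu)$ satisfies $e'\leq(\nu+((\log(\mu\nu))')_-)e$. So $\eta\leq C\Psi$ by (\ref{bv}), and $q\leq CJ\Psi$ by integration. On the other hand
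$$
(\eta q)'=q^2/\mu+c\eta^2\geq2\nu\eta q,
$$
so $\eta q\geq\Psi^2$ and $\eta(0)\geq\alpha/(CJ)$. We reach $\eta(0)=\alpha$ after multiplying by a constant at most $CJ$. The ratio $q/\eta$ decreases whenever it exceeds $\mu\nu$. By (\ref{bv}) it is at most $C\mu\nu$, and $\eta'/\eta\leq C\nu$. This defines $C_0$.

\vskip0.2cm
For $j\geq2$ we have to solve
$$
\Div V_j=d,\qquad \big(-A^2\partial_2(V^1_j)'+B^2\partial_1(V^2_j)'+g\big)'=c\,\partial_1V_j^2,
$$
where, with sums over $0<i<j$,
$$
d=-\sum\{V_i^1,V^2_{j-i}\},\qquad g=\sum\Big(A^2\{(V_i^1)',V_{j-i}^1\}+B^2\{(V_i^2)',V_{j-i}^2\}\Big).
$$
By parity, $d=\sum d_k\cos k_1\xi_1\cos k_2\xi_2$ and $g=\sum g_k\sin k_1\xi_1\sin k_2\xi_2$, with $0\leq k_1,k_2\leq j$. Being a sum of Jacobians, $d$ has mean zero. If $k_1k_2=0$, the mode $k$ of $V_j$ is determined by the first equation, and the second one is void. Otherwise we write this mode as
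$$
\big((k_2p+d_k/k_1)\sin k_1\xi_1\cos k_2\xi_2,\ -k_1p\cos k_1\xi_1\sin k_2\xi_2\big).
$$
Let $q$ be the corresponding coefficient of $Q$, and $\mu_k=A^2k_2^2+B^2k_1^2\geq\mu$. Then
$$
p'=\frac q{\mu_k}-f,\qquad q'=ck_1^2p,\qquad f=\frac{A^2k_2d_k'/k_1+g_k}{\mu_k}.
$$
By induction, $f$ and $f'$ are $\lessapprox\Psi^j$. Take $p=q=0$ at $s=-\tau$.

On $[-\tau,-J]$, the function $e=|k|k_1|p|+|q|$ satisfies $e'\leq1.1e+2j^2|f|$, whereas $j\nu\geq1.3$. Hence $e\lessapprox\Psi^j$ there. On $[-J,0]$ we use instead $e=j|p|+|q|/(\mu\nu)$. Since $k_1\leq j$ and $\mu_k\geq\mu$,
$$
e'\leq\big(j\nu+((\log(\mu\nu))')_-\big)e+j|f|.
$$
With (\ref{bv}) this gives $p\lessapprox\Psi^j$ on the whole interval. Integrating $q'=ck_1^2p$ gives $q\lessapprox\Psi^j$. The bounds on $p'$ and $p''$, like the one on $\eta''$, follow from the equations and $|a'|\leq J$.
\end{proof}

\section{Nested waves and radial squeezing}\label{nest}

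\begin{proof}[Proof of Proposition \ref{prop2}]
Until the last step we work in setting (II). Set
$$
N=\lceil2(1/\delta-1)\alpha^{-1}\log\sigma\rceil,\qquad \Lambda=\lceil\sigma^{32M}\rceil,\qquad R=\Lambda^2.
$$
Define wavelengths $\ell_k$ and graded scales $\rho^{(k)}$ by
$$
\rho_0^{(0)}=\exp(-4\sigma^\delta),\qquad \ell_k=R^{-10}\rho_0^{(k)},\qquad \rho_0^{(k+1)}=\sigma^{-3M}\ell_k.
$$
Then $\rho^{(k+1)}\leq R^{-5}\rho^{(k)}$ and $\log\rho_0^{(N)}\lessapprox1/\alpha$.

\vskip0.2cm
\emph{Step 1: the induction.} Let $X^{(0)}=X$. By (\ref{A3}), $\osc X\leq1$ at the scale $\rho^{(0)}$. For $k<N$ we construct symmetric solutions $X^{(k+1)}=X^{(k)}+w_k+v_k$ to (\ref{lag}) such that, at the scale $\rho^{(k+1)}$,
\begin{equation}\label{ind}
\mul{v_k}\leq\sigma^{-M},\qquad \|w_k\|+\|v_k\|\leq1,\qquad \osc X^{(k+1)}\leq1.
\end{equation}
The wave $w_k$ is defined as follows. Let $F_*$ be the diagonal $2\times2$ block of $\nabla X$ on $\cC$ at $t=0$. Write the corresponding block of $\nabla X^{(k)}$ at time $t$ as $\operatorname{diag}(A_k,B_k)F_*$. Let $r_k(t)$ be the radius of $X^{(k)}(t,\cC)$. Then $A_kB_k=r_0(0)/r_k$, and we put $c_k=B_k(r_0(0)/r_k)^3$. Apply Lemma \ref{wave} to $(A_k,B_k,c_k)$, and denote by $a_k,\eta_k,\Psi_k$ the associated functions. Then
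\begin{gather*}
w_k=\ell_k(A_kV^1e_z+B_kV^2e_r),\qquad V=\sum_{j\leq n}\chi^jV_j(s,\xi),\\
\xi=\ell_k^{-1}F_*(z,r-1),\qquad \chi=\psi(\xi_1/R)\psi(\xi_2/R).
\end{gather*}
This field is supported in a tube of radius $\sigma^CR\ell_k$ around $\cC$. In Steps 2 to 4 we assume that the construction and its estimates are available for the indices below $k$.

\vskip0.2cm
\emph{Step 2: the motion of the circle.} Let $S_k=\sum_{i<k}\eta_i$. It increases with $s$ and $k$, and $S_k(0)=k\alpha\leq C\log\sigma$. Near $\cC$ we have $\chi=1$, and $\partial_1V_1^1(s,0)=\eta$. Hence $a_{i+1}-a_i-\eta_i$ and its first two derivatives are $\lessapprox\Psi_i^2+\sigma^{-20}$. After summation,
\begin{equation}\label{sum}
a_k=a_0+S_k+e_k,\qquad |e_k|+|e_k'|+|e_k''|+\int|e_k'|\lessapprox\alpha.
\end{equation}
Also $a_0(0)=0$ and $|a_0'|\leq\beta$ by (\ref{A2}), so $a_0=o(1)$.

We claim that the squeezing occurs late. Let $s_i$ be the largest $s\leq0$ with $S_i(s)\leq1$. For $s\leq s_i$ we have $a_i\leq2$, hence $\Psi_i(s)\leq\alpha e^{-c_*(s_i-s)}$ with an absolute $c_*>0$. If $i\leq i'\leq\min(k,i+1/(2\alpha))$ and $s\leq s_i$, it follows that
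$$
S_{i'}(s)\leq\tfrac12+(\log\sigma)^{C'}e^{-c_*(s_i-s)}.
$$
So $s_{i'}\geq s_i-C'\log\log\sigma$. There are $O(\log\sigma)$ such groups of indices, and therefore $s_k\geq-J/2$.

Consequently $S_k=o(1)$ on $[-\tau,-J]$. Together with (\ref{sum}), $0\leq S_k'\leq C_0S_k/2$ and $|r_k'|\leq1/\sigma$, this proves (\ref{hyp}) for $(A_k,B_k,c_k)$. The wave $w_k$ is thus well defined, and
\begin{equation}\label{decay}
\Psi_k\leq\alpha\min\big(1,e^{c_*(s+J/2)}\big)\leq W.
\end{equation}

\vskip0.2cm
\emph{Step 3: pointwise bounds.} Let $Y=X^{(k)}+w_k$. Since $\osc X^{(k)}\leq1$ at the scale $\rho^{(k)}$, the matrices $\partial_t^j\nabla X^{(k)}$, $j\leq2$, are within $R^{-5}$ of their values on $\cC$ throughout the tube. There, up to an error $\sigma^C/R$ with two time derivatives, the meridional block of $\nabla Y$ is
\begin{equation}\label{model}
\operatorname{diag}(A_k,B_k)\,E\,F_*,\qquad E=I+\sum\chi^j\nabla_\xi V_j.
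\end{equation}
Up to the same error, $Y$, $\nabla\Theta$ and the $\theta\theta$ entry of $\nabla Y$ have their values on $\cC$. For these frozen values,
\begin{gather*}
U/\sigma=\operatorname{diag}(a_k',B_k'/B_k)+\operatorname{diag}(A_k,B_k)E'E^{-1}\operatorname{diag}(A_k,B_k)^{-1},\\
b=-\sigma^2\frac{c_k}{B_k}\operatorname{diag}(A_k,B_k)^{-1}E^{-T}e_2,\qquad U_{21}-U_{12}=\frac{\sigma Q}{A_kB_k\det E}.
\end{gather*}
The first formula estimates $U_{11}$, $U_{22}$ and $U_{21}$, because $B_k/A_k\leq C$. The last one then estimates $U_{12}$. The terms of degree greater than $n$ in $Q$ are at most $\sigma^C\alpha^n$. By Lemma \ref{wave} and (\ref{sum}), in the tube
\begin{equation}\label{inside}
\begin{gathered}
|U_{11}-\sigma S_k'|+|U_{22}+\sigma S_k'|+|U_{12}|+|U_{21}|+|b_1|/\sigma\lessapprox\sigma\alpha,\\
G=(1+o(1))\sigma^2e^{S_k}.
\end{gathered}
\end{equation}
In particular $0\leq\sigma S_k'\leq C_0\sigma S_k/2\leq C_0\sqrt G$. For $s\geq-J$, the defect in the tube is therefore $\lessapprox\sigma\alpha=\sigma^{9\delta}$.

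Now fix any label $y$, and consider the last tube which contains it, if there is one. The later waves vanish at $y$. The corrections $v_i$ change $U,b,\dd$ by less than $\sigma^{-10}$ in total. For $s\leq-J$ the waves themselves are smaller than any power of $\sigma$, by (\ref{decay}). Hence $Y$ has the following properties.
\begin{itemize}
\item[(a)] At every $(t,y)$, either $U,b,\dd$ are within $\sigma^{-5}$ of those of $X$, or $s\geq-J$, $\dd\leq\sigma^{10\delta}$, and (\ref{inside}) holds for some index at most $k$.
\item[(b)] $Y$, $\dot Y$ and the $\theta\theta$ entry of $U$ are within $\sigma^{-5}$ of those of $X$.
\item[(c)] $|\partial_t^j\nabla Y|\leq\sigma^{2/\delta+50}$ for $j\leq2$. This follows from (\ref{model}), (\ref{sum}) and (\ref{A3}).
\end{itemize}
The same argument gives (a)--(c) for $X^{(k+1)}$, once (\ref{ind}) is proved.

\vskip0.2cm
\emph{Step 4: the correction.} Write $\ell=\ell_k$ and use the scale $\rho=\rho^{(k+1)}$. By (\ref{zoom}),
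$$
\osc Y\leq CR^{-5}+\sigma^C\rho_0/\ell\leq\sigma^{-2M}.
$$
Since $X^{(k)}$ is an exact solution, $\cR(Y)=\cR(Y)-\cR(X^{(k)})$ is supported in the tube, and each of its terms contains a factor $V$. With brackets taken in $(z,r)$,
$$
\cR_1=\frac{Y_2}r\{Y_1,Y_2\}-1,\qquad \cR_2=\Big(\sum_{i=1,2}\{\ddot Y_i,Y_i\}-\Phi'(Y_2)\{\Theta,Y_2\}\Big)e_\theta.
$$
In the difference $\cR(Y)-\cR(X^{(k)})$, replace $\partial_t^j\nabla X^{(k)}$ and $\nabla\Theta$ by their values on $\cC$, $Y_2/r$ by $r_k$, and $\Phi'(Y_2)$ by $r_k^{-3}$. By (\ref{zoom}) and (\ref{decay}), this costs at most $\sigma^CR^{-5}W$ in the norm $[\,\cdot\,]$. Here and below, bounds on $\cR_1$ include two time derivatives.

Since $G(0,\cdot)=\sigma^2$ on $\cC$, what remains is the error of $V$ in (\ref{planar}), multiplied by $\sigma^2\det F_*$ in the second equation. The terms in which $\chi$ is not differentiated cancel up to degree $n$, and the remaining ones are at most $\sigma^C\alpha^nW\leq R^{-3}W$. The terms in which $\chi$ is differentiated twice vanish, because $\{\chi^i,\chi^j\}=0$. In the terms with one derivative of $\chi$, the periodic factor has the form $V_i$ or $V_i\nabla V_j$, possibly with time derivatives. It is odd under $\xi\mapsto-\xi$, and so has mean zero. Thus each scalar component of $\cR(Y)$ has the form
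\begin{equation}\label{res}
R^{-1}g(t,\xi,\xi/R)+\tilde g,\qquad [\tilde g]\leq\sigma^CR^{-3}W.
\end{equation}
The function $g$ is a trigonometric polynomial of mean zero in $\xi$. It is compactly supported in its last variable, and is bounded by $\sigma^CW$ together with its space derivatives of order at most $m+1$. With (a)--(c), this shows that $Y$ is good.

To estimate $\cN(Y)$ we use (\ref{divcurl}) and $\|\cN_i\|_{L^2}=\|\cR_i\|_{\dot H^{-1}}$. A function $f$ supported within a distance $d<1/2$ of $\cC$ satisfies
$$
\|f\|_{\dot H^{-1}}\leq Cd\,|\log d|^{1/2}\|f\|_{L^2},
$$
by Schur's test for the kernel $|x-y|^{-1}$. Our tube has $|\log d|\leq\sigma$ and volume at most $\sigma^CR^2\ell^2$. So $\tilde g$ contributes at most $\sigma^C\ell^2/R$ to $\|\cN(Y)\|$. Taking a periodic primitive, we write the first term of (\ref{res}) as the divergence of a field of size $\sigma^C\ell W/R$, plus a term of size $\sigma^CW/R^2$. It contributes at most $\sigma^C\ell^2$.

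Let $h=2\pi\ell/|(F_*)_{11}|\geq\rho_0$ be the axial period. Then $\TT-1$ acts only on the slow variable $\xi/R$, in $g$ as well as in $w_k$, and gains a factor $1/R$. Moreover $\mul{(\TT-1)(X^{(k)}-y)}\leq CR^{-5}$, and $[(\TT-1)\nabla\Theta]\leq\sigma^Ch$. With (\ref{lip}) we obtain
$$
\|\cN(Y)\|\leq\sigma^C\ell^2,\quad \|(\TT-1)\cN(Y)\|\leq\sigma^C\ell^2/R,\quad \|\TT L_Y\TT^{-1}-L_Y\|\leq\sigma^C/R.
$$
Lemma \ref{average} applies with $D=\sigma^{7M}$, and provides $v_k$. Since $\|w_k\|\leq\sigma^CR\ell^2$, the bounds (\ref{ind}) hold. The induction is complete.

\vskip0.2cm
\emph{Step 5: return to the whole interval.} By (\ref{ind}) and (\ref{A3}), there is $\HH\geq\exp(\sigma^\delta)$, with $\log\HH\lessapprox\sigma^{1-9\delta}$, such that
$$
\sum_{j\leq2}\|\partial_t^j(X^{(N)}-X)(t)\|_{H^m}\leq\HH\,W(t),\qquad \|X-y\|_{C^2H^m}\leq\HH.
$$
Let $\tilde X=X+\vartheta(s)(X^{(N)}-X)$ on $[-1,0]$, where the smooth cutoff $\vartheta$ vanishes for $s\leq-\tau$ and equals $1$ for $s\geq1-\tau$. We now use setting (I) and the uniform scale
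$$
\rho_0=\exp(-\sigma^{1-17\delta/2}).
$$
Note that $\HH=\rho_0^{-o(1)}$. Where $\vartheta$ varies, $W\leq\exp(-\sigma^{1-8\delta}/4)$, which is smaller than any power of $\rho_0$. Therefore $\|\cN(\tilde X)\|_0\leq\rho_0^m$.

Let $Y-y$ be the truncation of $\tilde X-y$ to frequencies at most $1/\rho_0$. Then
$$
\|Y-\tilde X\|_{C^2H^i}\leq\HH^C\rho_0^{m-i}\quad(0\leq i\leq m),\qquad \|\cN(Y)\|_0\leq\HH^C\rho_0^m.
$$
By Bernstein's inequality, in the norms of order $2m+4$ we have $\osc Y\leq\HH^C\rho_0$ and $\|\cN(Y)\|\leq\HH^C$. By interpolation, $\|\cN(Y)\|\leq\HH^C\rho_0^{m/2}$ in the norm of order $m+2$. Since $m\geq10$, the residual $\cR(Y)$ is pointwise at most $\rho_0$, and $Y$ is good by (a)--(c). Lemma \ref{correct}, at order $m+2$, gives a solution $X^+=Y+v$ on $[-1,0]$ with $\|v\|\leq\HH^C\rho_0^{m/2}$. Hence
$$
\|X^+-\tilde X\|_{C^2H^{m/2-1}}\leq\HH^C\rho_0\leq e^{-\sqrt\sigma},\qquad \|X^+-y\|_{C^2H^{m+2}}\leq\rho_0^{-m-3}\leq e^{\sigma/2}.
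$$
As $\tilde X=X$ for $t\leq-\tau/\sigma=-\sigma^{-7\delta}$, this proves (\ref{close}). It also shows that $X^+$ inherits (a)--(c) from $X^{(N)}$, up to exponentially small errors.

It remains to check admissibility. By (\ref{sum}), the level of $X^+$ is given by
$$
\sigma_+^2=(1+o(1))\sigma^2e^{N\alpha}=(1+o(1))\sigma^{2/\delta}.
$$
The bounds (\ref{A3}) follow from (c) and $\sigma_+^\delta\geq\sigma/2$. By (a), (b) and (\ref{inside}), we have $|U|+|b_1|+G_-\leq\sigma^2\leq\sigma_+^{3\delta}$ and $G\leq(1+o(1))\sigma_+^2$, which gives (\ref{A2}). For (\ref{A1}), changes of size $O(\sigma^{-5})$ are absorbed by the margin $(1/\sigma-1/\sigma_+)\eps$. In the second alternative of (a),
$$
|t|^\gamma\dd\leq2(J/\sigma)^{11\delta}\sigma^{10\delta}\leq\eps/2.
$$
So $X^+$ is admissible of order $m+2$ and level $\sigma_+$.
\end{proof}

\end{document}
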